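# Natural Operations on Barsotti-Tate Groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p$ be an odd prime and $k$ an algebraically closed field of characteristic $p$. We prove three theorems. The first is a superrigidity theorem: up to twists by the determinant, every $F$-isocrystal on the moduli stack of $p$-divisible groups over $k$ comes from an algebraic representation. The same holds on Drinfeld's stack attached to a split reductive group with simply connected derived group. The second theorem lists, up to isomorphism, all constructions of a $p$-divisible group out of finitely many $p$-divisible groups that commute with base change in characteristic $p$. The third does the same in mixed characteristic. Beyond the obvious constructions, only the exterior powers of groups of dimension one occur.

**Résumé.** Soient $p$ un nombre premier impair et $k$ un corps algébriquement clos de caractéristique $p$. Nous montrons que tout $F$-isocristal sur le champ des groupes $p$-divisibles sur $k$ provient d'une représentation algébrique, à torsion près par le déterminant. Nous déterminons ensuite, en caractéristique $p$ puis en caractéristique mixte, toutes les constructions sur les groupes $p$-divisibles compatibles au changement de base. Outre les constructions évidentes, on ne trouve que les puissances extérieures des groupes de dimension un.

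## 0. Introduction

The word *operation* in the title has the following meaning. Let $\mathcal O$ be either $k$ or a complete discrete valuation ring of characteristic zero with residue field $k$. We consider $\mathcal O$-schemes $S$ on which the maximal ideal of $\mathcal O$ is locally nilpotent. Fix integers $0<d_i<h_i$ for $i=1,\dots,n$.

An *operation over $\mathcal O$* is a rule $\Phi$ which takes $p$-divisible groups $X_i$ of height $h_i$ and dimension $d_i$ over such an $S$, and returns a $p$-divisible group $\Phi(X_1,\dots,X_n)$ over $S$, compatibly with isomorphisms and base change. Equivalently, it is a $p$-divisible group over the moduli stack
$$\mathcal X=\mathrm{BT}_{h_1,d_1}\times\dots\times\mathrm{BT}_{h_n,d_n}.$$
We require no universal property and no link with linear algebra.

Some operations are obvious. One may return a fixed group, one of the $X_i$, or its dual $X_i^\vee$, and one may form direct sums. When $\mathcal O=k$ there are also Frobenius twists. Moreover, the determinants of the $X_i$ form a torsor $\delta$ under $\Delta=(\mathbb Z_p^\times)^n$, so an operation $\Phi$ with an action of $\Delta$ has a twist $\delta(\Phi)$.

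Operations of a different kind were discovered by Hedayatzadeh [He]. He showed that a $p$-divisible group $X$ of dimension one has exterior powers $\bigwedge^rX$, and that they commute with base change. Hopkins and Lurie [HL, §3] gave another construction, and today these groups can also be obtained from the prismatic classification of Gardner and Madapusi [GM]. These existence results leave open the following problem.

**Question 0.1.** *Which operations exist? Do the exterior powers in dimension one belong to a larger family of tensor constructions, or are they the only ones?*

It is observed in [He] that slopes obstruct most tensor constructions. That argument, like the lists of Satake and Deligne in Hodge theory [De], tells us which *representations* can give $p$-divisible groups. It says nothing about an operation that is not already known to come from a representation. Our first result, reminiscent of the superrigidity theorem of Margulis [Ma], closes this gap for arbitrary slopes.

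We will prove (Theorem 4.4) that every $F$-isocrystal on $\mathcal X_k$ has the form
$$\bigoplus_\lambda \mathcal V_\lambda\otimes\delta(N_\lambda).$$
Here $\mathcal V_\lambda$ is the tensor construction on the universal Dieudonné crystals attached to an irreducible representation of $\prod\mathrm{SL}_{h_i}$, and the $N_\lambda$ are uniquely determined isocrystals over $k$ with an action of $\Delta$. The proof also applies to the stacks $\mathrm{BT}^{G,\mu}_\infty$ of Drinfeld [Dr] and Gardner–Madapusi for split $G$, including the types $E_6$ and $E_7$.

We then answer Question 0.1 completely. The *basic operations* are $X_i$ and $X_i^\vee$, together with $\bigwedge^rX_i$ if $d_i=1$ and $\bigwedge^rX_i^\vee$ if $d_i=h_i-1$, for $0<r<h_i$. In mixed characteristic (Theorem 5.7), every operation is isomorphic to
$$\delta\Big(H\oplus\bigoplus_{\Psi\text{ basic}}\Psi\otimes_{\mathbb Z_p}L_\Psi\Big),$$
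where $H$ is a $p$-divisible group over $\mathcal O$ and the $L_\Psi$ are finite free $\mathbb Z_p$-modules, all with an action of $\Delta$. In characteristic $p$ (Theorem 5.5) one has to add Frobenius twists, and nothing else. Both statements are equivalences of categories. We know of no earlier classification of natural crystals or of operations.

Two restrictions should be pointed out. As in [He], the prime $p$ is odd, and Theorem 5.5 fails for $p=2$ (Example 6.5). Also, we do not treat non-split groups, such as those attached to $\pi$-divisible modules. For these the slope condition is weaker, and Bültel [Bü] has found further constructions in characteristic $p$.

Here is an outline of the proof. By de Jong's theorem [dJ], an $F$-isocrystal on $\mathcal X_k$ is determined by its restriction to the ordinary locus. That locus is the classifying stack of a single group scheme, and its $F$-isocrystals are essentially representations of a parabolic subgroup. We must show that those which extend to $\mathcal X_k$ are representations of the whole group.

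In height two, de Jong's theorem supplies enough endomorphisms to cut such a representation into strings. Igusa's theorem on the supersingular point then forces each string to be a representation of $\mathrm{SL}_2$. In general, each root of the unipotent radical gives a map from the height two stack to $\mathcal X$, and the resulting actions of $\mathrm{SL}_2$ generate an action of the whole group. Finally, the classification up to isomorphism follows from a study of lattices at the ordinary point and from the absence of modular forms of negative weight.

The role of the parabolic subgroup is suggested by the parabolicity theorem of D'Addezio [DA] and by the local monodromy theorem of D'Addezio and van Hoften [DvH], although we use neither. The passage from rank one to the whole group is a Lie algebra form of the extension criterion of Cline, Parshall and Scott [CPS]. The presentation of $\mathcal X$ that we use is due to Lau [La].

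Chapter 1 contains two extension results for morphisms. In Chapter 2 we describe the $F$-isocrystals on the ordinary locus. Chapter 3 deals with height two, and Chapter 4 proves superrigidity. In Chapter 5 we classify the operations, and Chapter 6 contains examples.

### Conventions

Stacks are taken in the fpqc topology, and actions of profinite groups are continuous. The Dieudonné crystal $\mathbb D$ is covariant, with Frobenius normalized so that $\mathbb Q_p/\mathbb Z_p$ has slope $0$ and $\mu_{p^\infty}$ has slope $-1$.

By *rigidity* we mean the following fact [Ka3, §1.1]. Over a ring in which $p$ is nilpotent, a homomorphism of $p$-divisible groups is determined by its reduction modulo a nilpotent ideal, and a homomorphism of the reductions lifts after multiplication by a power of $p$.

### Notations

- $W=W(k)$, $K=W[1/p]$, and $\sigma$ is the Frobenius.
- $\mathbb Z_p(1)=\varprojlim\mu_{p^j}=\underline{\mathrm{Hom}}(\mathbb Q_p/\mathbb Z_p,\mu_{p^\infty})$.
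- $G$ is a split reductive group over $\mathbb Z_p$ with simply connected derived group $G^1$ and split maximal torus $T$. We fix a minuscule cocharacter $\mu$ of $T$ which is non-trivial on each simple factor of $G^{\rm ad}$.
- $M$ is the centralizer of $\mu$, and $R_U$ is the set of roots $\alpha$ with $\langle\alpha,\mu\rangle=1$. These roots span a commutative unipotent group $U$, with Lie algebra $\mathfrak u$ over $\mathbb Z_p$. We put $P=MU$.
- $T^1,M^1,P^1$ are the intersections of $T,M,P$ with $G^1$. The symbols $\mathfrak t^1,\mathfrak m^1,\mathfrak p^1,\mathfrak g^1$ denote Lie algebras over $\mathbb Q_p$.
- $\Delta=M(\mathbb Z_p)/M^1(\mathbb Z_p)=(G/G^1)(\mathbb Z_p)$.
- $\mathcal A$ is the group scheme $M(\mathbb Z_p)\ltimes(\mathfrak u\otimes\mathbb Z_p(1))$.
- In the *linear case*, $G=\prod\mathrm{GL}_{h_i}$, and $\mu(x)$ has $d_i$ diagonal entries $x$ followed by $h_i-d_i$ entries $1$ in the $i$-th factor. The stack $\mathcal X$ is the one above, and $X_0$ is the point $\big(\mu_{p^\infty}^{d_i}\oplus(\mathbb Q_p/\mathbb Z_p)^{h_i-d_i}\big)_i$.
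- In general, $\mathcal X=\mathrm{BT}^{G,\mu}_\infty$ as in [GM], and $X_0$ is the $G$-torsor obtained by pushing out the Breuil–Kisin twist along $\mu$. Our proofs in the linear case do not use [GM].

## 1. Results from Algebraic Geometry

In this chapter we define crystals on a stack, and we show that morphisms extend from a dense open substack.

**Definition 1.1.** A *thickening* is a $W$-algebra $A$ in which $p$ is nilpotent, together with an ideal $I\ni p$ and divided powers on $I$ compatible with those on $pW$. A *crystal* on a stack $\mathcal Z$ over $k$ assigns a finite projective $A$-module to each thickening $(A,I)$ and each $x\in\mathcal Z(A/I)$, compatibly with base change and with isomorphisms of $x$.

An *$F$-crystal* is a crystal $\mathcal E$ with an isomorphism $\varphi:\sigma^*\mathcal E\to\mathcal E$ in the isogeny category. We write $F\text{-Isoc}(\mathcal Z)$ for the category of $F$-crystals up to isogeny, and call its objects *$F$-isocrystals*.

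**Remark 1.2.** Let $Y\to\mathcal Z$ be a morphism from an affine scheme. Suppose that every $x\in\mathcal Z(A/I)$ lifts to $Y(A'/IA')$ for some faithfully flat $A$-algebra $A'$. By faithfully flat descent, a crystal on $\mathcal Z$ is then the same as a crystal on $Y$ with a descent datum on $Y\times_{\mathcal Z}Y$.

**Theorem 1.3** (de Jong [dJ, Theorem 1.1 and Corollary 1.2]). *Restriction from $\operatorname{Spec}k[[z]]$ to its generic point is fully faithful on $F$-crystals and on $p$-divisible groups.*

**Construction 1.4.** For the rest of this chapter, let $\mathcal X=\varprojlim\mathcal X_j$ be the limit of a tower of smooth (formal) Artin stacks of finite type over $\mathcal O$, with affine diagonals and smooth surjective transition maps. Let $\mathcal X^\circ$ be the preimage of an open substack of $\mathcal X_1$ which is dense in the special fibre.

As in [La, §1.3], there is a covering $Y=\varprojlim Y_j\to\mathcal X$ with the following properties. The $Y_j$ are smooth and affine, and the maps $Y_j\to\mathcal X_j$ and $Y_{j+1}\to Y_j$ are smooth and surjective. The base change of $Y\to\mathcal X$ to an affine scheme is the limit of a tower of smooth surjections. Such a tower has a section over an ind-étale covering, and ind-étale coverings lift to thickenings. So Remark 1.2 applies.

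Choose a function $f$ on $Y_1$ which is a non-zero divisor on the special fibre, and such that $Y[1/f]$ maps to $\mathcal X^\circ$. Both $Y$ and $Y\times_{\mathcal X}Y$ are limits of smooth schemes. By flatness, the pullbacks of $f$ are non-zero divisors on them, modulo any power of the maximal ideal of $\mathcal O$. Hence an identity between sections of vector bundles, morphisms of crystals, or homomorphisms of $p$-divisible groups on these schemes can be checked after inverting the pullbacks of $f$. We refer to this as *density*.

When $\mathcal O=k$, an *arc* is a $k$-morphism $\operatorname{Spec}k[[z]]\to Y$ along which $f$ is non-zero.

**Lemma 1.5.** *Let $\mathcal O=k$. A section of a vector bundle over $Y[1/f]$ which is regular along every arc is regular on $Y$.*

*Proof.* The bundle is a summand of a free one, so it suffices to consider a function. It comes from some $Y_j[1/f]$. If it is not regular on the smooth variety $Y_j$, it has a pole along a component of $\{f=0\}$, and hence along a formal curve transversal to that component at a general closed point. This curve lifts to $Y$, because the transition maps are smooth and surjective and $k[[z]]$ is strictly henselian. ∎

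**Proposition 1.6.** *Let $\mathcal O=k$. The restriction $F\text{-Isoc}(\mathcal X)\to F\text{-Isoc}(\mathcal X^\circ)$ is fully faithful.*

*Proof.* Faithfulness follows from density. Lift $(Y_j)$ to a tower of smooth formal $W$-schemes with smooth transition maps. Let $R$ be the $p$-adic completion of the limit of their coordinate rings, and let $R'$ be the completion of $R[1/f]$. A morphism of crystals on $Y$ is the same as a horizontal map between their values on $R$.

Let $u:\mathcal E|_{\mathcal X^\circ}\to\mathcal E'|_{\mathcal X^\circ}$ be a morphism of $F$-crystals, and put $N=\mathrm{Hom}_R(\mathcal E(R),\mathcal E'(R))$. Then $u$ defines an element of $N\otimes R'$. By smoothness, each arc lifts to a homomorphism $R\to W[[z]]$, and this extends to $R'\to W((z))^\wedge$. Let $\Sigma\subseteq N\otimes R'$ consist of the elements whose image under each such lift lies in $N\otimes W[[z]]$. Theorem 1.3 gives $u\in\Sigma$.

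If $s\in\Sigma$, then Lemma 1.5 shows that $s\equiv s_0\bmod p$ for some $s_0\in N$. Since $pW((z))^\wedge\cap W[[z]]=pW[[z]]$, the element $(s-s_0)/p$ is again in $\Sigma$. By iteration, $\Sigma=N$, so $u\in N$. By density, $u$ is horizontal and commutes with $\varphi$ and with the descent data. ∎

**Proposition 1.7.** *For any $\mathcal O$, restriction from $p$-divisible groups on $\mathcal X$ to $p$-divisible groups on $\mathcal X^\circ$ is fully faithful.*

*Proof.* By density and descent, it suffices to extend a homomorphism $u:\Phi\to\Phi'$ from $Y[1/f]$ to $Y$. Over $k$, apply Theorem 1.3 and Lemma 1.5 to the maps between the Hopf algebras of $\Phi'[p^j]$ and $\Phi[p^j]$.

Now work modulo a power of the maximal ideal of $\mathcal O$. By rigidity, some $p^lu_k$ lifts to a homomorphism $v$ over $Y$, and $v=p^lu$ over $Y[1/f]$. By density, $v$ kills $\Phi[p^l]$. So $v/p^l$ is the required extension. ∎

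## 2. The Ordinary Locus

### 2.1 The stack

**Proposition 2.1.**

- *(a) The stack $\mathcal X$ is as in Construction 1.4, with $\mathcal X^\circ$ the classifying stack of $\underline{\mathrm{Aut}}(X_0)=\mathcal A$.*
- *(b) There is a $\Delta$-torsor $\delta$ on $\mathcal X$ whose restriction to $\mathcal X^\circ$ is given by the projection $\mathcal A\to\Delta$.*
- *(c) For each $\alpha\in R_U$ there is a morphism $\iota_\alpha:\mathrm{BT}_{2,1}\to\mathcal X$ preserving the base points. On the group $\mathbb Z_p^\times\ltimes\mathbb Z_p(1)$ of automorphisms of determinant one, it is given by the coroot $\alpha^\vee$ and the root group of $\alpha$.*

*In the linear case this holds over $\mathcal O$. For general $G$ we assert it only over $k$.*

*Proof.* Consider the linear case first. The stacks of truncated Barsotti-Tate groups form a tower as required, by Grothendieck's theorem [Il], and the ordinary locus is dense [We]. An ordinary group is an extension of an étale group by a multiplicative one. It is therefore locally isomorphic to the split group, whose automorphism group scheme is $\mathcal A$. This proves (a).

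Over a perfect ring, the top exterior power of $\mathbb D(X_i)$ with Frobenius $p^{d_i}\varphi$ is a unit-root crystal of rank one, which gives a $\mathbb Z_p^\times$-torsor. Pro-étale torsors are insensitive to perfection and to nilpotents, so we obtain $\delta$. For (c), send $E$ to the tuple obtained from $X_0$ by substituting $E$ for the summand $\mu_{p^\infty}\oplus\mathbb Q_p/\mathbb Z_p$ singled out by $\alpha$.

Now let $G$ be arbitrary. By [GM, Theorems D and E], the stacks $\mathcal X_j=\mathrm{BT}_j^{G,\mu}$ form a tower as required and have dimension zero, and $\mathcal X_1$ is a gerbe over the stack of $G$-zips. Let $\mathcal X_j^\circ$ and $\mathcal X^\circ$ be the preimages of the dense open zip stratum (compare [MY]).

Every geometric point of $\mathcal X^\circ$ is isomorphic to $X_0$, by [Wo, §7]. So $\mathcal X_j^\circ$ is a reduced zero-dimensional stack with one point, hence the classifying stack of a finite group scheme. In the limit, $\mathcal X^\circ$ is the classifying stack of $\underline{\mathrm{Aut}}(X_0)$, and this group scheme is quasi-syntomic. We may therefore compute it on quasi-syntomic rings $R$.

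Its $R$-points are the sections over $R^{\rm syn}$ of the twist of $G$ by $\mathrm{Ad}\circ\mu$ and the Breuil–Kisin line bundle. The sections of the $j$-th power of that line bundle are $0$ for $j<0$, $\underline{\mathbb Z_p}(R)$ for $j=0$, and $\mathbb Z_p(1)(R)$ for $j=1$ [BL]. Hence the sections of the twist of $G$ lie in the twist of $P=M\ltimes U$, and they form $\mathcal A(R)$.

For (b), use functoriality along $G\to G/G^1$. For (c), use functoriality along the homomorphism $\mathrm{GL}_2\to G$ which is the root homomorphism of $\alpha$ on $\mathrm{SL}_2$ and sends $\mathrm{diag}(x,1)$ to $\mu(x)$. In both cases [GM, Theorem A] identifies the stacks attached to general linear groups with stacks of $p$-divisible groups. ∎

### 2.2 Ordinary data

From here to the end of Chapter 4 we take $\mathcal O=k$.

**Definition 2.2.** An *ordinary datum* consists of an isocrystal $(D,\varphi)$ over $k$, a continuous homomorphism $\rho:M(\mathbb Z_p)\to\mathrm{Aut}(D,\varphi)$, and a $\mathbb Z_p$-linear map $\theta:\mathfrak u\to\mathrm{End}_K(D)$ with commutative image, such that
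$$\theta(u)\varphi=p\,\varphi\,\theta(u),\qquad \rho(m)\theta(u)\rho(m)^{-1}=\theta(\mathrm{Ad}(m)u).$$
The first relation says that $\theta(u)$ lowers slopes by one, so $\theta(u)$ is nilpotent. Ordinary data form an abelian tensor category $\mathcal T$, in which $\theta$ acts on tensor products by the Leibniz rule.

**Proposition 2.3.** *Evaluation at $X_0$ gives a tensor equivalence $F\text{-Isoc}(\mathcal X^\circ)\simeq\mathcal T$.*

*Proof.* An $\mathcal A$-torsor is trivialized by ind-étale coverings and successive extractions of $p$-th roots of units. All of these lift to thickenings. By Remark 1.2, a crystal on $\mathcal X^\circ$ is thus a finite free $W$-module $D_0$ with an action of $\mathcal A(A/I)$ on $D_0\otimes A$, functorial in the thickening $(A,I)$. The action of $M(\mathbb Z_p)$ is a continuous representation $\rho$. Put $D=D_0[1/p]$.

Consider one root subgroup $\mathbb Z_p(1)=\operatorname{Spec}k[x^{1/p^\infty}]/(x-1)$. Its universal thickening $B=A_{\rm cris}$ is the completed divided power envelope of $W[x^{\pm1/p^\infty}]$ along $x-1$. It is topologically graded by $\mathbb Z[1/p]/\mathbb Z$, with $x^s$ in degree $s$. The part $B_0$ of degree zero embeds in $K[[x-1]]=K[[t]]$, where $t=\log x$. The action of the subgroup is a matrix
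$$g=\sum_s g_s\in\mathrm{GL}(D_0\otimes B)\quad\text{with}\quad g(xy)=g(x)g(y).$$

Comparing bidegrees, we get $g_s(x)g_{s'}(y)=0$ for $s\ne s'$ and $g_s(x)g_s(y)=g_s(xy)$. So the $\epsilon_s=g_s(1)$ are orthogonal idempotents with sum $1$, almost all zero, and $g_s=g_s\epsilon_s$. The Frobenius of $B$ multiplies degrees by $p$. Since $g$ commutes with $\varphi$, we obtain
$$\epsilon_0=\sum_{p^js=0}\varphi^j\epsilon_s\varphi^{-j}\quad\text{for all }j.$$
For large $j$ the right side is $1$. Hence $g$ has entries in $B_0$.

A multiplicative matrix over $K[[t]]$ has the form $\exp(t\theta)$ with $\theta\in\mathrm{End}_K(D)$. As Frobenius sends $t$ to $pt$, compatibility with $\varphi$ means that $\theta\varphi=p\varphi\theta$. The group law of $\mathcal A$ gives the other conditions of Definition 2.2. A map commutes with $\exp(t\theta)$ exactly when it commutes with $\theta$, so the functor is fully faithful.

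Conversely, let an ordinary datum be given. Take a $\rho$-stable lattice and add its images under all monomials in $\theta(\mathfrak u)$. The result is a lattice $D_0$ stable under $\rho$ and $\theta(\mathfrak u)$. Since $t$ has divided powers in $B$, the matrices $\exp(t\theta(u))$ preserve $D_0\otimes B$, and they define an $F$-crystal on $\mathcal X^\circ$. ∎

**Construction 2.4.** An algebraic representation $V$ of $G$ over $\mathbb Q_p$ gives an ordinary datum, again denoted $V$. Its isocrystal is $(V\otimes K,\mu(p)^{-1}\sigma)$, and $\rho$ and $\theta$ are the natural actions.

This datum comes from an $F$-isocrystal $\mathcal V$ on $\mathcal X$. In the linear case, the standard representation of $\mathrm{GL}_{h_i}$ corresponds to $\mathbb D(X_i)$. Indeed, the homomorphism $x:\mathbb Q_p/\mathbb Z_p\to\mu_{p^\infty}$ acts on Dieudonné modules by $\log x$ [SW, §4], up to a sign which we absorb into $t$. The other representations are obtained from sums, duals and Schur functors. For general $G$, take the crystalline realization of the vector bundle attached to a $G$-stable lattice in $V$.

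If $N$ is an isocrystal over $k$ with an action of $\Delta$, we obtain an $F$-isocrystal $\delta(N)$ on $\mathcal X$ by twisting a stable lattice by $\delta$. Its datum is $N$, with $\theta=0$ and with $\rho$ factoring through $\Delta$.

## 3. The Case of Height Two

In this chapter $G=\mathrm{GL}_2$ and $\mathcal X=\mathrm{BT}_{2,1}$. So $M(\mathbb Z_p)$ is the commutative group of matrices $m=\mathrm{diag}(m_1,m_2)$, the only root in $R_U$ is $\alpha(m)=m_1/m_2$, and $\theta$ is a single operator. We identify $\Gamma=M^1(\mathbb Z_p)$ with $\mathbb Z_p^\times$ through $\alpha^\vee$. The standard datum $V$ has a basis $v_1,v_2$ with $\theta v_2=v_1$.

Let $\operatorname{Spec}k[[z]]\to\mathcal X$ be the universal deformation of the supersingular group. Its generic point $\eta$ maps to $\mathcal X^\circ$, so Proposition 2.3 gives an exact tensor functor $D\mapsto D_\eta$ from $\mathcal T$ to $F\text{-Isoc}(\eta)$.

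**Definition 3.1.** Let $\mathcal C\subseteq\mathcal T$ be the full subcategory of those $D$ for which $D_\eta$ extends to $\operatorname{Spec}k[[z]]$.

This category contains the datum of every $F$-isocrystal on $\mathcal X$, in particular $V$.

**Lemma 3.2.** *The category $\mathcal C$ is stable under tensor products, duals, kernels and cokernels in $\mathcal T$. In particular it is stable under direct summands.*

*Proof.* Tensor products and duals are clear. Let $u:D\to D'$ be a morphism in $\mathcal C$. By Theorem 1.3, a multiple of $u_\eta$ extends to a morphism of $F$-crystals over $k[[z]]$. Its kernel is a reflexive, hence free, $W[[z]]$-module with connection and Frobenius. It is therefore an $F$-crystal, and it extends $(\ker u)_\eta$. Cokernels follow by duality. ∎

**Lemma 3.3.** *Let $N$ be an ordinary datum with $\theta=0$. If $\mathrm{Sym}^lV\otimes N$ lies in $\mathcal C$ for some $l\ge0$, then $\Gamma$ acts trivially on $N$.*

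*Proof.* The datum $N$ is a summand of $(\mathrm{Sym}^lV)^\vee\otimes\mathrm{Sym}^lV\otimes N$, so it lies in $\mathcal C$. Since $\theta=0$, its isoclinic parts are summands in $\mathcal T$, and we may assume that $N$ is isoclinic.

By Grothendieck's specialization theorem, the extension of $N_\eta$ to $k[[z]]$ is isoclinic at both points. It is therefore isogenous to a constant $F$-crystal [Ka2, §2.7]. On the other hand, $N_\eta$ is the twist of $N$ by the representation
$$\mathrm{Gal}(\bar\eta/\eta)\to M(\mathbb Z_p)\xrightarrow{\rho}\mathrm{Aut}(N,\varphi).$$
So this representation is trivial.

The image of the first arrow lies in $\Gamma$, because $\delta$ is trivial over $k[[z]]$. It equals $\Gamma$ by Igusa's theorem [Ka1, Theorem 4.3], which says that the Galois group acts on the Tate module of the étale quotient through all of $\mathbb Z_p^\times$. ∎

**Remark 3.4.** Let $D$ be an ordinary datum. Suppose that $Q\subseteq D$ is stable under $\varphi$ and $\rho$, that $\theta^{l+1}Q=0$, and that $\theta^l$ is injective on $Q$. Let $N$ be $Q$ with zero operator $\theta$ and with action $m\mapsto m_2^{-l}\rho(m)$. Then $\theta^j(v_2^l)\otimes q\mapsto\theta^jq$ is an isomorphism of ordinary data
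$$\mathrm{Sym}^lV\otimes N\xrightarrow{\ \sim\ }Q\oplus\theta Q\oplus\dots\oplus\theta^lQ .$$
We call such a subobject of $D$ a *string*.

**Lemma 3.5.** *A simple object $D$ of $\mathcal C$ is a direct sum of strings.*

*Proof.* By Lemma 3.2, $\mathrm{End}_{\mathcal T}(D)$ is a finite-dimensional division algebra over $\mathbb Q_p$. Choose $j\geq1$ such that $j\nu\in\mathbb Z$ for every slope $\nu$ of $D$. For $m\in M(\mathbb Z_p)$, let $\gamma(m)$ act by the scalar $\alpha(m)^{j\nu}$ on the part of slope $\nu$.

This operator commutes with $\varphi$ and $\rho$, and $\gamma(m)\theta=\alpha(m)^{-j}\theta\gamma(m)$. As $M(\mathbb Z_p)$ is commutative, $\rho(m)^j\gamma(m)$ is an endomorphism of the datum $D$. It generates a field over $\mathbb Q_p$, so it is semisimple. Hence $\rho(m)^j$, and then $\rho(m)$, is semisimple.

It follows that $\rho(M(\mathbb Z_p))$ generates a product of fields inside $\mathrm{End}(D,\varphi)$. Since isocrystals over $k$ form a semisimple category, every subspace of $D$ stable under $\varphi$ and $\rho$ has a stable complement. Choose a stable complement $Q_l$ of $\ker\theta^l+\theta(\ker\theta^{l+2})$ in $\ker\theta^{l+1}$. By the theory of the Jordan form, $D$ is the direct sum of the strings generated by the $Q_l$. ∎

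**Proposition 3.6.** *For every $D$ in $\mathcal C$ there is an algebraic action of $\mathrm{SL}_2$ on the $K$-vector space $D$ in which $\alpha^\vee(a)$ acts by $\rho(\alpha^\vee(a))$ for $a\in\mathbb Z_p^\times$, and $\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)\in\mathfrak{sl}_2$ acts by $\theta$.*

*Proof.* If $D$ is a direct sum of strings $\mathrm{Sym}^lV\otimes N_l$, then $\Gamma$ acts trivially on each $N_l$ by Lemmas 3.2 and 3.3. We then let $\mathrm{SL}_2$ act through the first factors. So it suffices to decompose $D$ into strings. By Lemma 3.5, the proposition holds for the composition factors of $D$ in $\mathcal C$.

Consequently $D=\bigoplus_{j\in\mathbb Z}D_j$, where $D_j$ is the generalized eigenspace of $\Gamma$ for the character $a\mapsto a^j$. These spaces are stable under $\varphi$ and $\rho$, and $\theta D_j\subseteq D_{j+2}$. For $j\ge0$, the map $\theta^j:D_{-j}\to D_j$ is bijective, because this is true on each composition factor. The Lefschetz decomposition now shows that $D$ is the direct sum of the strings generated by $Q_l=D_{-l}\cap\ker\theta^{l+1}$. ∎

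## 4. The Main Theorem for $F$-Isocrystals

We return to a general pair $(G,\mu)$. Fix a Borel subgroup of $P$ containing $T$.

**Lemma 4.1.** *For every root $\beta$ of $M$ there is $\gamma\in R_U$ with $\langle\beta,\gamma^\vee\rangle=\pm1$. The coroots $\gamma^\vee$ with $\gamma\in R_U$ generate the coroot lattice.*

*Proof.* The simple factor of $G^1$ containing $\beta$ has exactly one simple root $\alpha$ in $R_U$. It has coefficient one in the highest root, so it is long. It is joined to the component of the Dynkin diagram of $M$ to which $\beta$ belongs, and the conjugates of $\beta$ under the Weyl group of $M$ span the roots of that component. So some conjugate $\gamma$ of $\alpha$ under this Weyl group is not orthogonal to $\beta$. As $\gamma$ is long and $\gamma\neq\pm\beta$, we have $\langle\beta,\gamma^\vee\rangle=\pm1$.

The second claim follows from $s_\beta\gamma\in R_U$ and $(s_\beta\gamma)^\vee=\gamma^\vee\mp\beta^\vee$. ∎

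Let $\mathcal E$ be an $F$-isocrystal on $\mathcal X$, with ordinary datum $(D,\varphi,\rho,\theta)$. The map $\rho$ is a continuous homomorphism of $p$-adic Lie groups, so it has a derivative. Together with $\theta$, this derivative defines a representation $\tau:\mathfrak p^1\to\mathrm{End}_K(D)$.

**Lemma 4.2.** *The representation $\tau$ extends uniquely to $\mathfrak g^1$, and hence gives an algebraic representation $\tau$ of $G^1$ on $D$.*

*Proof.* For a simple root $\beta$, let $e_\beta,h_\beta\in\mathrm{End}_K(D)$ be the images of the Chevalley generators in $\mathfrak p^1$. If $\beta$ is a root of $M$, the image $f_\beta$ of the third generator is also defined. If $\beta\in R_U$, apply Proposition 3.6 to $\iota_\beta^*\mathcal E$. It provides an operator $f_\beta$ completing $e_\beta,h_\beta$ to an $\mathfrak{sl}_2$-triple. Such an operator is unique, and this proves the uniqueness in the lemma.

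We check Serre's relations, using the following fact. In a finite-dimensional $\mathfrak{sl}_2$-module, a vector of weight $-j\le0$ which is killed by $e^{j+1}$ is also killed by $f$.

Let $\alpha\in R_U$ be simple, and view $\mathrm{End}_K(D)$ as a module under the triple $(e_\alpha,h_\alpha,f_\alpha)$. For a simple root $\beta\ne\alpha$, the operator $e_\beta$ has weight $-j=\langle\beta,\alpha^\vee\rangle$. The relation $(\mathrm{ad}\,e_\alpha)^{j+1}e_\beta=0$ holds because it holds in $\mathfrak p^1$. Hence $[e_\beta,f_\alpha]=0$.

In the same way, $f_\alpha$ commutes with $\tau(h)$ for $h\in\mathfrak t^1$ with $\alpha(h)=0$. So $[\tau(h),f_\alpha]=-\alpha(h)f_\alpha$ for all $h\in\mathfrak t^1$. The corresponding relations for roots $\alpha$ of $M$ hold in $\mathfrak p^1$.

Finally, let $\beta\neq\gamma$ be any two simple roots. We now know that $f_\gamma$ is a highest weight vector, of weight $-\langle\gamma,\beta^\vee\rangle$, for the triple of $\beta$. Therefore $(\mathrm{ad}\,f_\beta)^{1-\langle\gamma,\beta^\vee\rangle}f_\gamma=0$. By Serre's theorem we obtain a representation of $\mathfrak g^1$ extending $\tau$. It integrates because $G^1$ is simply connected. ∎

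**Lemma 4.3.** *For $x\in\mathfrak g^1$ and $m\in M(\mathbb Z_p)$ we have*
$$\rho(m)\tau(x)\rho(m)^{-1}=\tau(\mathrm{Ad}(m)x),\qquad\varphi\,\tau(x)\varphi^{-1}=\tau(\mathrm{Ad}(\mu(p))^{-1}x).$$
*Moreover, $\rho=\tau$ on $M^1(\mathbb Z_p)$.*

*Proof.* In each formula, the two sides are representations of $\mathfrak g^1$ which agree on $\mathfrak p^1$ by Definition 2.2. So they agree everywhere.

For $m\in M^1(\mathbb Z_p)$, the operator $\rho'(m)=\rho(m)\tau(m)^{-1}$ therefore commutes with $\tau(G^1)$. It follows that $\rho'$ is a homomorphism. For $\gamma\in R_U$, Proposition 3.6 applied to $\iota_\gamma^*\mathcal E$ shows that $\rho\circ\gamma^\vee$ is algebraic. It has the same derivative as $\tau\circ\gamma^\vee$, so the two are equal. By Lemma 4.1, $\rho'$ is trivial on $T^1(\mathbb Z_p)$.

Let $\beta$ be a root of $M$, with root group $x_\beta$, and take $\gamma$ as in Lemma 4.1. The commutator of $\gamma^\vee(-1)$ and $x_\beta(y)$ is $x_\beta(-2y)$. Since $p$ is odd, $\rho'$ is trivial on $x_\beta(\mathbb Z_p)$. These subgroups and $T^1(\mathbb Z_p)$ generate $M^1(\mathbb Z_p)$. ∎

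For each dominant weight $\lambda$ of $G^1$, choose a representation $V_\lambda$ of $G$ whose restriction to $G^1$ is irreducible of highest weight $\lambda$. This is possible because characters of $T^1$ extend to $T$. We take $V_0$ to be trivial.

**Theorem 4.4 (The Main Theorem for $F$-isocrystals).** *Consider the category of families $(N_\lambda)$ of isocrystals over $k$ with an action of $\Delta$, almost all of them zero. The functor*
$$(N_\lambda)_\lambda\longmapsto\bigoplus_\lambda\mathcal V_\lambda\otimes\delta(N_\lambda)$$
*is an equivalence from this category to $F\text{-Isoc}(\mathcal X)$.*

*Proof.* By Propositions 1.6 and 2.3, we may work with ordinary data. A morphism between the data of two $F$-isocrystals on $\mathcal X$ is $\mathfrak p^1$-linear, hence $G^1$-linear. Schur's lemma now shows that the functor is fully faithful.

Given $\mathcal E$ with datum $D$, put $N_\lambda=\mathrm{Hom}_{G^1}(V_\lambda\otimes K,D)$. The formulas of Lemma 4.3 hold for both $D$ and $V_\lambda$. So $\varphi$ and $M(\mathbb Z_p)$ act on $N_\lambda$ by conjugation, and $M^1(\mathbb Z_p)$ acts trivially. The isotypic decomposition $\bigoplus V_\lambda\otimes N_\lambda\to D$ is then an isomorphism of ordinary data. ∎

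## 5. The Main Theorem for $p$-Divisible Groups

Throughout this chapter we are in the linear case.

### 5.1 The basic operations

We use the main theorem of [He, Chapter 8]. If $X$ has height $h$ and dimension one, there is a universal alternating morphism $X^r\to\bigwedge^rX$ to a $p$-divisible group of height $\binom hr$, and it remains universal after any base change.

**Definition 5.1.** Consider the pairs $(i,r)$ with $0<r<h_i$ and
$$\min(r,\ h_i-r,\ d_i,\ h_i-d_i)=1.$$
The *basic operation* of index $(i,r)$ is $\bigwedge^rX_i$ if $d_i=1$, and $\bigwedge^{h_i-r}X_i^\vee$ if $d_i=h_i-1>1$. In the remaining cases it is $X_i$ for $r=1$ and $X_i^\vee$ for $r=h_i-1$.

For a basic operation $\Psi$, let $V_\Psi$ be the representation of $G$ over $\mathbb Z_p$ obtained by applying the same construction to $\mathbb Z_p^{h_i}$. Its restriction to $G^1$ is $\bigwedge^r\mathbb Z_p^{h_i}$. The cocharacter $\mu$ has two consecutive weights on it. We write $V_\Psi=a_\Psi\oplus b_\Psi$ accordingly, with $a_\Psi$ of the larger weight.

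**Lemma 5.2.** *We have $\Psi(X_0)\cong(a_\Psi\otimes\mu_{p^\infty})\oplus(b_\Psi\otimes\mathbb Q_p/\mathbb Z_p)$. The group $M(\mathbb Z_p)$ acts naturally, and $u\otimes x\in\mathfrak u\otimes\mathbb Z_p(1)$ acts as $1+u\otimes x$, where $u$ maps $b_\Psi$ to $a_\Psi$.*

*Proof.* The statement is clear for $X_i$, and it is preserved by duality. So let $\Psi=\bigwedge^rX_i$ with $d_i=1$, and let $Z$ be the right side. Write sections of the $p^l$-torsion of the $i$-th component of $X_0$ as $x_j+y_j$, with $x_j$ multiplicative and $y_j$ étale. The formula
$$(x_j+y_j)_{j=1}^r\longmapsto y_1\wedge\dots\wedge y_r+\sum_j y_1\wedge\dots\wedge x_j\wedge\dots\wedge y_r$$
defines an $\mathcal A$-equivariant alternating morphism to $Z$, whose values generate $Z[p^l]$. The induced map $\Psi(X_0)\to Z$ is thus surjective on each level. It is an isomorphism because the heights agree, and it is equivariant by the uniqueness in the universal property. ∎

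In particular, the ordinary datum of $\mathbb D(\Psi)$ is $V_\Psi[1/p]$ up to a Tate twist.

**Lemma 5.3.**

- *(a) The maps from $\mathbb Z_p[M^1(\mathbb Z_p)]$ to $\mathbb Z_p\times\prod_\Psi\mathrm{End}(b_\Psi)$ and to $\mathbb Z_p\times\prod_\Psi\mathrm{End}(a_\Psi)$ are surjective. Here the first factor is the augmentation.*
- *(b) For $\alpha\in R_U$, the weights of $a_\Psi$ pair with $\alpha^\vee$ to $0$ or $1$, and those of $b_\Psi$ to $0$ or $-1$. Each weight of $a_\Psi$ pairs to $1$ with some $\alpha^\vee$, and $\mathfrak u\cdot b_\Psi=a_\Psi$.*

*Proof.* Part (b) is read off from the standard basis of $\bigwedge^r\mathbb Z_p^{h_i}$.

For (a), by Burnside's theorem and Nakayama's lemma, it suffices to show that the trivial representation and the $b_\Psi/p$ are absolutely irreducible and pairwise non-isomorphic, and likewise for the $a_\Psi/p$. We may consider one variable at a time. Write $\mathbb Z_p^h=a\oplus b$ for its standard representation.

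If $1<d<h-1$, the $b_\Psi$ are $b$ and $a^\vee$, and the $a_\Psi$ are $a$ and $b^\vee$. The claim follows by restricting to $\mathrm{SL}(a)\times\mathrm{SL}(b)$.

If $d=1$, then $M^1=\mathrm{GL}(b)$. The $b_\Psi$ are the $\bigwedge^rb$ with $1\le r\le h-1$, and the $a_\Psi$ are their duals. Since $p$ is odd, the diagonal matrices with entries $\pm1$ act on the basis vectors of the exterior algebra of $b/p$ by distinct characters. The permutation matrices permute these lines transitively in each degree, and the claim follows. The case $d=h-1$ is dual. ∎

### 5.2 The main theorem: characteristic $p$

In this section $\mathcal O=k$. A *$\Delta$-lattice* is a finite free $\mathbb Z_p$-module with an action of $\Delta$. A *$\Delta$-pair* is an inclusion $L\subseteq L'$ of $\Delta$-lattices with finite index.

**Construction 5.4.** Let $\Psi$ be a basic operation and $L\subseteq L'$ a $\Delta$-pair. Choose a basis $(e_j)$ of $L$ such that $(p^{-n_j}e_j)$ is a basis of $L'$, and put
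$$\Psi\otimes(L\subseteq L'):=(\Psi\otimes L)\Big/\bigoplus_j\Psi[F^{n_j}]\,e_j\ \cong\ \bigoplus_j\Psi^{(p^{n_j})}.$$
Since $p=VF$, the subgroup that we divide by is the sum of the images of the maps $\Psi[F^l]\to\Psi\otimes L$, $y\mapsto y\otimes x$, for $l\ge0$ and $x\in L\cap p^lL'$. So it does not depend on the basis, and $\Delta$ acts on the quotient. At $X_0$, the quotient is $(a_\Psi\otimes L'\otimes\mu_{p^\infty})\oplus(b_\Psi\otimes L\otimes\mathbb Q_p/\mathbb Z_p)$.

**Theorem 5.5 (The Main Theorem in characteristic $p$).** *Consider the category whose objects consist of a $p$-divisible group $H$ over $k$ with an action of $\Delta$ and a $\Delta$-pair $L_\Psi\subseteq L'_\Psi$ for each basic operation $\Psi$. The functor*
$$\big(H,(L_\Psi\subseteq L'_\Psi)_\Psi\big)\longmapsto\delta\Big(H\oplus\bigoplus_\Psi\Psi\otimes(L_\Psi\subseteq L'_\Psi)\Big)$$
*is an equivalence from this category to the category of operations over $k$.*

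*Proof.* By Propositions 1.7 and 2.1, the functor $\Phi\mapsto\Phi(X_0)$ embeds operations fully faithfully into $p$-divisible groups over $k$ with an action of $\mathcal A$. A homomorphism between two such groups is equivariant if and only if it induces a morphism of ordinary data. Indeed, the Dieudonné functor is faithful over $k$, and also over the coordinate ring of $\mathfrak u\otimes\mathbb Z_p(1)$, which is f-semiperfect [SW, Theorem A].

Let $\Phi$ be an operation. By Theorem 4.4, $\mathbb D(\Phi)\cong\bigoplus\mathcal V_\lambda\otimes\delta(N_\lambda)$, and the slopes at $X_0$ lie in $[-1,0]$. Write $\lambda=\sum c_{i,r}\omega_{i,r}$ in terms of fundamental weights. The largest and smallest slopes of $V_\lambda$ differ by
$$\sum_{i,r}c_{i,r}\min(r,\ h_i-r,\ d_i,\ h_i-d_i).$$
So $N_\lambda=0$ unless $\lambda=0$ or $\lambda$ is the highest weight of some $V_\Psi$.

In the latter case, after a Tate twist we may replace $\mathcal V_\lambda$ by $\mathbb D(\Psi)$. Then $N_\lambda$ has slope zero, so $N_\lambda=K\otimes N_\Psi$ for a $\mathbb Q_p$-representation $N_\Psi$ of $\Delta$. Thus $\Phi(X_0)$ is equivariantly isogenous to
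$$H^0\oplus\bigoplus_\Psi\Psi(X_0)\otimes N_\Psi,$$
where $\mathcal A$ acts on the $p$-divisible group $H^0$ through $\Delta$.

Now decompose $\Phi(X_0)$ into its multiplicative, local-local and étale parts:
$$\Phi(X_0)=(L^{\rm m}\otimes\mu_{p^\infty})\oplus\Phi^{\rm ll}\oplus(L^{\rm e}\otimes\mathbb Q_p/\mathbb Z_p).$$
The lattices $L^{\rm m}$ and $L^{\rm e}$ are stable under $M(\mathbb Z_p)$. By Lemma 5.3(a) they split as
$$L^{\rm e}=L_0^{\rm e}\oplus\bigoplus_\Psi b_\Psi\otimes L_\Psi,\qquad L^{\rm m}=L_0^{\rm m}\oplus\bigoplus_\Psi a_\Psi\otimes L'_\Psi.$$
Here $L_\Psi$ and $L'_\Psi$ are $\Delta$-stable lattices in $N_\Psi$, and $L_0^{\rm e}$ and $L_0^{\rm m}$ belong to $H^0$.

The quasi-isogeny $1+u\otimes x$ is an automorphism of $\Phi(X_0)$ for the universal point $x$ of $\mathbb Z_p(1)$, and this point is not divisible by $p$. Hence $\mathfrak u\cdot L^{\rm e}\subseteq L^{\rm m}$. Lemma 5.3(b) then gives $L_\Psi\subseteq L'_\Psi$.

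Let $H$ be the summand of $\Phi(X_0)$ formed by $L_0^{\rm m}$, $\Phi^{\rm ll}$ and $L_0^{\rm e}$. Then $\Phi$ and the operation attached to $(H,(L_\Psi\subseteq L'_\Psi))$ have equivariantly isomorphic values at $X_0$. So they are isomorphic.

It remains to compare morphisms. By Theorem 4.4, a morphism in the isogeny category between two operations of the stated form is given by $\Delta$-equivariant rational maps between the groups $H$ and between the spaces $N_\Psi$. It is integral at $X_0$ exactly when it is integral on $H$ and preserves the lattices $L_\Psi$ and $L'_\Psi$. ∎

### 5.3 The main theorem: mixed characteristic

Now let $\mathcal O$ be a discrete valuation ring as in the introduction, with uniformizer $\pi$. Let $\mathcal Y\to\mathrm{BT}_{2,1}$ be the total space of the determinant torsor. Let $E$ be the universal group on $\mathcal Y$, and put $\omega=\mathrm{Lie}(E)^{-1}$.

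The stack $\mathcal Y$ is pro-étale over $\mathrm{BT}_{2,1}$. So it is flat over $\mathcal O$, and density holds for its ordinary locus, which is the classifying stack of $\mathbb Z_p^\times\ltimes\mathbb Z_p(1)$. Thus a section of a vector bundle on $\mathcal Y$ or on $\mathcal X$, modulo any power of $\pi$, is determined by its value at the base point. We also write $\iota_\alpha$ for the composite $\mathcal Y\to\mathcal X$. The torsor $\iota_\alpha^*\delta$ is trivial on $\mathcal Y$.

**Lemma 5.6.** *On $\mathcal Y_k$ the following hold.*

- *(a) For $j>0$, the line bundle $\omega^{-j}$ has no non-zero section.*
- *(b) We have $E^\vee\cong E$. Moreover $\iota_\alpha^*\Psi\cong E^{c(\Psi,\alpha)}\oplus C$ with $C$ constant, where $c(\Psi,\alpha)$ is the number of weights of $a_\Psi$ which pair to $1$ with $\alpha^\vee$. At the base point, the two summands correspond to the $\alpha^\vee$-weights $\pm1$ and $0$.*

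*Proof.* (a) Let $s$ be a section, and let $\mathrm{Ha}\in H^0(\omega^{p-1})$ be the Hasse invariant. The function $s^{p-1}\mathrm{Ha}^j$ is constant, and it vanishes at a supersingular point. So $s$ vanishes at the base point, and $s=0$.

(b) Apply Theorem 5.5 to $\mathrm{BT}_{2,1}$, whose only basic operation is $E$. In both cases we have $L=L'$, because the lattice at the base point is, under $\mathrm{SL}_2$, a sum of standard and trivial lattices. The twist by $\delta$ disappears on $\mathcal Y$. ∎

**Theorem 5.7 (The Main Theorem in mixed characteristic).** *Consider the category whose objects consist of a $p$-divisible group $H$ over $\mathcal O$ with an action of $\Delta$ and a $\Delta$-lattice $L_\Psi$ for each basic operation $\Psi$. The functor*
$$\big(H,(L_\Psi)_\Psi\big)\longmapsto\delta\Big(H\oplus\bigoplus_\Psi\Psi\otimes L_\Psi\Big)$$
*is an equivalence from this category to the category of operations over $\mathcal O$.*

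*Proof.* By rigidity and Theorem 5.5, a morphism between two operations of this form is diagonal, and is given by maps of the lattices and by a lift of a map between the groups $H_k$. So the functor is fully faithful.

Let $\Phi$ be an operation over $\mathcal O$. Let $(H_k,(L_\Psi\subseteq L'_\Psi))$ describe $\Phi_k$ as in Theorem 5.5, and write $\Phi_k(X_0)=H_k\oplus Z_k$.

*Step 1: an isogeny from a standard operation.* By Lemma 5.3(a), some element of $\mathbb Z_p[M^1(\mathbb Z_p)]$ acts as $1$ on the trivial representation and as $0$ on all $a_\Psi$ and $b_\Psi$. It acts on $\Phi(X_0)$ and lifts the projector onto $H_k$. By rigidity, we obtain an equivariant decomposition $\Phi(X_0)=H\oplus Z$, and $\mathcal A$ acts on $H$ through $\Delta$. Put
$$\Phi'=\delta\Big(H\oplus\bigoplus_\Psi\Psi\otimes L_\Psi\Big).$$

The group $Z$ is a deformation of the ordinary group $Z_k$. Its Serre–Tate parameter [Ka3] is an element of
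$$\mathrm{Hom}\Big(\bigoplus b_\Psi\otimes L_\Psi,\ \bigoplus a_\Psi\otimes L'_\Psi\Big)\otimes_{\mathbb Z_p}(1+\pi\mathcal O),$$
and it is fixed by $M^1(\mathbb Z_p)$. By Lemma 5.3(b), no $a_\Psi$ shares a weight of $T^1$ with any $b_{\Psi'}$. So the first tensor factor has no non-zero invariants, and the parameter is torsion.

Consequently, a multiple of the natural isogeny $\Phi'_k(X_0)\to\Phi_k(X_0)$ lifts to an isogeny $\Phi'(X_0)\to\Phi(X_0)$. This lift is equivariant by rigidity. By Proposition 1.7, it extends to a homomorphism $u:\Phi'\to\Phi$.

*Step 2: $L_\Psi=L'_\Psi$ for all $\Psi$.* Fix $\alpha\in R_U$ and pull back to $\mathcal Y$ along $\iota_\alpha$. The determinant of $\mathrm{Lie}(u)$ is a section $s$ of the line bundle
$$\mathcal L=\det\mathrm{Lie}(\Phi)\otimes\det\mathrm{Lie}(\Phi')^{-1}.$$
As $\mathcal O$ has characteristic zero, the value of $s$ at the base point is $\pi^l$ times a generator, for some $l\geq0$. So $s$ vanishes modulo $\pi^l$. By flatness, $s/\pi^l$ is a section of $\mathcal L$, and it is non-zero modulo $\pi$.

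Let $p^{n_{\Psi,j}}$ be the elementary divisors of $L_\Psi\subseteq L'_\Psi$. By Construction 5.4 and Lemma 5.6(b), we have $\mathcal L_k\cong\omega^{-w}$ with
$$w=\sum_{\Psi,j}c(\Psi,\alpha)\,(p^{n_{\Psi,j}}-1).$$
Lemma 5.6(a) forces $w=0$. For each $\Psi$ there is an $\alpha$ with $c(\Psi,\alpha)>0$. Hence all $n_{\Psi,j}$ vanish.

*Step 3: lifting the isomorphism.* We now have an isomorphism $\Phi'_k\cong\Phi_k$. Suppose that it lifts modulo $\pi^j$. By Grothendieck–Messing theory [Me], the obstruction to lifting it modulo $\pi^{j+1}$ is a section $o$ of $\mathrm{Lie}(\Phi_k)\otimes\mathrm{Lie}(\Phi_k^\vee)$ on $\mathcal X_k$. At the base point,
$$\mathrm{Lie}(\Phi_k)=\mathrm{Lie}(H_k)\oplus\bigoplus_\Psi a_\Psi\otimes L_\Psi\otimes k.$$
The component of $o(X_0)$ along $\mathrm{Lie}(H_k)$ vanishes, since the projection $\Phi'(X_0)\to H$ is defined over $\mathcal O$.

Let $\chi$ be a weight of some $a_\Psi$, and choose $\alpha\in R_U$ with $\langle\chi,\alpha^\vee\rangle=1$. By Lemma 5.6(b), the pullbacks of $\mathrm{Lie}(\Phi_k)$ and $\mathrm{Lie}(\Phi_k^\vee)$ to $\mathcal Y_k$ are sums of copies of $\omega^{-1}$ and of the trivial bundle. The weight space of $\chi$ lies in the fibre of the copies of $\omega^{-1}$. So the corresponding components of $o(X_0)$ are values of sections of $\omega^{-1}$ and $\omega^{-2}$. They vanish by Lemma 5.6(a).

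Thus $o(X_0)=0$, and so $o=0$. By induction the isomorphism lifts modulo every power of $\pi$, and the lifts are compatible by rigidity. Therefore $\Phi'\cong\Phi$. ∎

## 6. Examples

**Example 6.1.** Once the determinants are trivialized, every operation is a direct sum of operations in one variable each. So $p$-divisible groups that are neither étale nor multiplicative admit nothing resembling a tensor product. If $1<d_i<h_i-1$ for all $i$ and $\mathcal O$ has characteristic zero, the only operations are then sums of a constant group and of copies of the $X_i$ and $X_i^\vee$.

**Example 6.2.** Let $n=1$ and $d=1$. The basic operations are exactly the exterior powers $\bigwedge^rX$ with $0<r<h$. The computation of Lemma 5.2 with $r=h$, together with Proposition 1.7, gives $\bigwedge^hX\cong\delta(\mu_{p^\infty})$, where $\Delta=\mathbb Z_p^\times$ acts by scalars. In this sense the construction of [He] exhausts the operations on groups of dimension one.

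**Example 6.3.** The only non-trivial irreducible representations of $\mathrm{SL}_h$ of dimension at most $h$ are the standard one and its dual. So, by Theorem 4.4, an $F$-isocrystal of rank at most $h$ on $\mathrm{BT}_{h,d}$ over $k$ has one of the forms
$$\delta(N),\qquad\mathbb D(X)\otimes\delta(N'),\qquad\mathbb D(X)^\vee\otimes\delta(N'),$$
with $N'$ of rank one. Up to these modifications, the rational Dieudonné crystal is therefore characterized by its rank and its compatibility with base change alone.

**Example 6.4.** Let $G$ be arbitrary, and let $\Phi$ be a $p$-divisible group on $\mathrm{BT}^{G,\mu}_\infty$ over $k$. As in the proof of Theorem 5.5, $\mathbb D(\Phi)$ involves only those $V_\lambda$ on which the weights of $\mu$ differ by at most one. These representations are listed in [De, §1.3].

For a spin group with the cocharacter of K3 type, the non-trivial ones are the spin representations. So $\mathbb D(\Phi)$ is built from the Kuga–Satake construction and a constant part. If $G^1$ has type $E_6$ or $E_7$, only $\lambda=0$ remains. Then $\mathcal A$ acts on $\Phi(X_0)$ through $\Delta$, and Proposition 1.7 gives $\Phi\cong\delta(H)$. These two stacks therefore carry no $p$-divisible groups other than twists of constant ones.

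**Example 6.5.** The list in Theorem 5.5 is incomplete for $p=2$. A group scheme of order two has local equation $y^2=cy$, and so it has a canonical section $y=c$, which is non-zero wherever the group is étale.

Apply this to the kernel of the Verschiebung $E^{(2)}\to E$, where $E$ has height two and dimension one in characteristic $2$. We obtain a natural homomorphism $\mathbb Z/2\to E^{(2)}$. The quotient of $E^{(2)}\oplus\mathbb Q_2/\mathbb Z_2$ by its graph is an operation. Its étale lattice at $X_0$ is not the direct sum of its isotypic parts under $M^1(\mathbb Z_2)$, so this operation does not appear in the list.
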